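\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{question}{Question}

\newcommand\RR{{\mathbb R}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\FF{{\mathbb F}}
\newcommand\DD{{\mathbb D}}
\newcommand\cW{\mathcal{W}}
\newcommand\cH{\mathcal{H}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\BM{{\mathrm{BM}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{int}

\title{Accessibility classes without coherence or bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

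\begin{document}

\begin{abstract}
We show that the accessibility classes of a $C^1$ partially hyperbolic diffeomorphism with center of dimension at most four are injectively immersed topological manifolds, whose dimension is lower semicontinuous. For these maps, which include all partially hyperbolic diffeomorphisms in dimension at most six, this solves the topological part of a problem of Rodriguez Hertz, Rodriguez Hertz and Ures.

The proof rests on an orbit theorem for continuous flows, valid in every dimension: an orbit whose covering dimension equals its rational dimension is a locally contractible integral homology manifold.
\end{abstract}

\maketitle

\section*{Introduction}

A $C^1$ diffeomorphism $f$ of a closed $d$-manifold $M$ is \emph{partially hyperbolic} if it preserves a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ in which $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. We write $s,c,u$ for the dimensions of the three bundles and assume $s,u\geq1$. The bundles $E^s$ and $E^u$ are tangent to continuous foliations $\cW^s$ and $\cW^u$ with $C^1$ leaves. The \emph{accessibility class} $AC(x)$ is the smallest set that contains $x$ and is a union of leaves of each foliation.

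When the two foliations are smooth, the orbit theorem \cite{Su} says that every class is an immersed manifold. Usually they are not smooth, even for analytic $f$. In their 2007 survey \cite[Problem~16]{HHU1}, F.~Rodriguez Hertz, J.~Rodriguez Hertz and Ures asked for a proof that the classes are always topological manifolds, and that the classes and their dimensions vary semicontinuously. A second part of the problem, which we do not address, asks for smoothness under a bunching condition.

For $c=1$, a class is either open or an immersed hypersurface \cite{HHU2}. For $c=2$, after the cases treated in \cite{RH,HS}, the following was obtained.

\begin{theorem}[J.~Rodriguez Hertz--V\'asquez \cite{RV}]\label{t=RV}
If $f$ is dynamically coherent and $c=2$, then every accessibility class is an immersed topological manifold.
\end{theorem}

Dynamical coherence means that $E^s\oplus E^c$ and $E^c\oplus E^u$ are tangent to invariant foliations. It is needed in \cite{RV} to define holonomies between center disks, and the hypothesis $c=2$ is needed to use separation in the plane. Structure theorems of this kind are a basic step in proofs of stable ergodicity, most recently in \cite{AU}. To our knowledge, none is available in the literature for $c\geq 3$, or for $c=2$ without coherence. We remove the coherence assumption and go up to $c=4$.

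\begin{thmA}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism with $\dim E^c\leq 4$. Then every accessibility class is an injectively immersed topological manifold. The maps $x\mapsto AC(x)$ and $x\mapsto\dim AC(x)$ are lower semicontinuous.
\end{thmA}

Here an immersion is a continuous map that is locally an embedding, and $\dim AC(x)$ is the dimension of the immersed manifold. No bunching, recurrence or invariant volume is assumed. In particular, the theorem covers every partially hyperbolic diffeomorphism of a manifold of dimension at most six.

\subsection*{Orbits of continuous flows}

Let $\phi^1,\dots,\phi^r$ be continuous flows on a finite-dimensional separable metric space. They define an action of the free product $G=\RR*\dots*\RR$. A \emph{family} in $G$ is a map of the form
\[a\mapsto \phi^{i_k}_{t_k(a)}\cdots\phi^{i_1}_{t_1(a)},\]
where the $t_j$ are continuous functions on a parameter space. A \emph{path} in $G$ is a family parametrized by $[0,1]$. We always give an orbit $X$ of $G$ the topology of the metric
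\[\rho(y,y')=\inf\big\{\diam\big(\gamma([0,1])y\big):\ \gamma\text{ a path in }G,\ \gamma(0)=1,\ \gamma(1)y=y'\big\}.\]
This metric dominates the ambient one, so the two topologies agree on compact subsets of $X$.

A \emph{generalized $n$-manifold} is a finite-dimensional, locally compact absolute neighborhood retract (ANR) with the local integral homology of $\RR^n$. We write $\dim$ for the covering dimension.

\begin{thmB}
Let $X=Gx$ be an orbit of finitely many continuous flows on a finite-dimensional separable metric space.
\begin{enumerate}
\item $X$ is locally compact and is a rational homology manifold, of some dimension $n(x)\leq \dim X$.
\item $X$ is a generalized manifold if and only if $\dim X=n(x)$.
\item If $X$ is a topological manifold, then $n(y)\geq n(x)$ for all $y$ in an ambient neighborhood of $x$.
\end{enumerate}
\end{thmB}

Accessibility classes are orbits of this type. For each of the two foliations, choose finitely many continuous foliation charts $(-2,2)^d$ whose inner cubes $(-1,1)^d$ cover $M$. In each chart, take the flows of the coordinate fields along the leaves, multiplied by a bump function equal to $1$ on the inner cube. The orbits of these flows are the accessibility classes. If $y$ and $y'$ are joined by a curve in a stable or unstable leaf, then $\rho(y,y')$ is at most the diameter of that curve.

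A connected generalized manifold $X$ has a \emph{Quinn index} $i(X)\in1+8\ZZ$, which equals $1$ for topological manifolds. The next result holds for every center dimension.

\begin{thmC}
Let $X=AC(x)$ be an accessibility class of a $C^1$ partially hyperbolic diffeomorphism, and let $n=n(x)$. Then $s+u\leq n\leq d$, and the following hold.
\begin{enumerate}
\item $X$ is a topological manifold if and only if $\dim X=n$ and $i(X)=1$.
\item If $n\leq s+u+2$ or $n\geq d-1$, then $X$ is a topological manifold.
\item If $n=d-2$, then $X$ is a generalized manifold.
\end{enumerate}
\end{thmC}

\begin{proof}[Proof of Theorem A]
Since $d\leq s+u+4$, every class falls under Theorem~C(2). Its inclusion in $M$ is continuous and injective, hence an immersion by local compactness. Theorem~B(3) gives the semicontinuity of the dimension. Finally, if $AC(x)$ meets an open set $O$, then $gx\in O$ for some $g\in G$, and so $gy\in AC(y)\cap O$ for all $y$ near $x$.
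\end{proof}

For $c=5$, items (2) and (3) of Theorem~C still cover all values of $n$.

\begin{corD}
If $\dim E^c=5$, then every accessibility class is a generalized manifold. It is a topological manifold unless it has codimension two and Quinn index different from $1$.
\end{corD}

Several techniques in the proofs have earlier sources. Leafwise flows were used in \cite{ACW} to argue about accessibility in the absence of a center foliation. Minimal carriers of homology classes in homogeneous spaces appear in \cite{Mo,BB}, and the transport of homology sheaves along isotopies is due to Bredon \cite[\S V.17]{Br}. We do not assume homological local connectedness; to do without it, we work on an auxiliary space lying over the orbit. The slicing argument for Theorem~C is modeled on the use of strainer maps by Perelman and by Lytchak--Nagano \cite{LN}, and on the sliced decompositions of Daverman--Preston \cite{DP}.

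\subsection*{Discussion about larger centers}

We do not solve the problem of \cite{HHU1} for $c\geq5$. Theorem~C reduces the manifold assertion to two numerical conditions. Neither is a formal consequence of Theorem~B(1); in particular, there are generalized manifolds with index different from $1$ \cite{BFMW}. The first case left open is the following.

\begin{question}
Does an accessibility class of codimension two always have Quinn index $1$?
\end{question}

\section{Notation and outline of the proof of Theorem C}

All spaces are separable and metrizable. The letter $R$ stands for $\ZZ$, $\QQ$ or a prime field $\FF_\ell$.

\subsection{Homology}
Our reference is \cite{Br}. Let $W$ be locally compact and finite-dimensional. We use sheaf cohomology $H^*$, its compactly supported version $H^*_c$, and Borel--Moore homology $H^\BM_*$. We write $H_*$ for Borel--Moore homology with compact supports; on ANRs this is singular homology. The number $\dim_RW$ is the largest $j$ such that $H^j_c(V;R)\neq0$ for some open set $V$. One has $\dim_RW\leq\dim_\ZZ W=\dim W$.

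Let $\DD_R$ be the dualizing complex of $W$, so that $H^{-q}_c(V;\DD_R)=H_q(V;R)$. Its cohomology sheaf $\cH_q(R)$ in degree $-q$ is generated by $V\mapsto H_q^\BM(V;R)$, and has stalks $H_q(W,W\setminus y;R)$. The space $W$ is an \emph{$R$-homology $n$-manifold} if all these stalks are $R$ for $q=n$ and zero otherwise.

We will use two standard facts about the top degree $n=\dim W$. First,
\begin{equation}\label{e=top}
\Gamma(V;\cH_n(\ZZ))=H_n^\BM(V;\ZZ)=\Hom(H^n_c(V;\ZZ),\ZZ).
\end{equation}
Second, by Mayer--Vietoris, $H^n_c(V;\ZZ)$ is generated by the classes coming from the members of any open cover of $V$.

\subsection{Results from geometric topology}
A space has the \emph{disjoint disks property} if any two maps of the $2$-disk into it can be approximated by maps with disjoint images. The \emph{disjoint arcs property} is defined in the same way with intervals. For locally compact ANRs these properties are local, and they extend to maps of compact polyhedra of dimension at most $2$ and $1$, respectively \cite{Da}. We use the following theorems.

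\begin{itemize}
\item[(T1)] An $R$-homology $n$-manifold is locally orientable and homologically locally connected over $R$, and has $\dim_R=n$. If $n\leq2$, it is a topological manifold. See \cite{Ha} and \cite[\S V.16]{Br}.
\item[(T2)] A locally path connected $\ZZ$-homology manifold is an ANR if it is \emph{locally simply connected}, in the sense that each neighborhood $U$ of a point contains a neighborhood whose loops contract in $U$. This follows from (T1) and the local Hurewicz theorem \cite{Ne}.
\item[(T3)] The index of a connected generalized manifold $W$, defined as $i(W\times\RR^5)$ in low dimensions, does not change on passing to a connected open subset or to $W\times\RR$. If $\dim W\geq5$, $i(W)=1$ and $W$ has the disjoint disks property, then $W$ is a topological manifold \cite{Qu,Ed,DH}.
\item[(T4)] If $W$ is a generalized manifold of dimension at least $3$, then $W$ has the disjoint arcs property and $W\times\RR^2$ has the disjoint disks property \cite[\S26]{Da}.
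\item[(T5)] A connected generalized $(d-1)$-manifold $A$ that is a closed subset of $\RR^d$ separates $\RR^d$. Attaching $A\times[0,\infty)$ along $A$ to the closure of one side gives a connected generalized $d$-manifold (\cite{Ra1}, and \cite{Bo} for the ANR property). In particular $i(A)=1$, by (T3).
\end{itemize}

A map has \emph{locally uniformly contractible fibers} if each neighborhood $U$ of a point contains a neighborhood $V$ such that $V\cap F$ is contractible in $U\cap F$ for every fiber $F$ that meets $V$.

\begin{itemize}
\item[(T6)] Let $W$ be locally compact and finite-dimensional, and let $W\to I$ be an open surjection onto an open interval, with contractible and locally uniformly contractible fibers. Then this map is a Hurewicz fibration \cite{Un}. If the fibers are surfaces, then $W$ is a topological $3$-manifold \cite[Proposition~4.2]{Fe}. See also \cite[\S4]{LN}.
\end{itemize}

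\subsection{Maps with local lifts}
A continuous map $t\colon W\to\RR^m$ \emph{has local lifts} if there is a continuous map $\lambda$ from a neighborhood of the graph of $t$ in $W\times\RR^m$ to $W$ such that
\[t(\lambda(y,b))=b\qquad\text{and}\qquad\lambda(y,t(y))=y.\]
Such a map is open. The property is inherited by restrictions to open sets, by the restrictions $t^{-1}(A)\to A$ over affine subspaces $A$, and by compositions with coordinate projections.

\subsection{Two propositions}
The first proposition uses the strong foliations to cut a class into slices.

\begin{proposition}[Local structure of a class]\label{p=local}
Let $X=AC(x)$. There are an open neighborhood $P$ of $x$ in $X$ and a map $t=(t^s,t^u)\colon P\to\RR^s\times\RR^u$ with local lifts such that $t(x)=0$ and $P$ is homeomorphic to $\RR^s\times\{t^s=0\}$.
\end{proposition}

Without coherence we do not know how to split off $\RR^s$ and $\RR^u$ at the same time. The second proposition shows that local lifts are an adequate substitute.

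\begin{proposition}[Slicing]\label{p=slice}
Let $W$ be locally compact and finite-dimensional, and let $t\colon W\to\RR^m$ have local lifts.
\begin{enumerate}
\item $W$ is an $R$-homology $n$-manifold if and only if all nonempty fibers are $R$-homology $(n-m)$-manifolds. The same holds for generalized manifolds.
\item If $W$ is a connected generalized manifold, then each component of each fiber has index $i(W)$.
\item If $m=1$ and $W$ is a generalized $3$-manifold, then $W$ is a topological manifold.
\item If $m=1$ and $W$ is a generalized manifold of dimension at least $4$, then $W\times\RR$ has the disjoint disks property.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem C from Theorem B and the two propositions}
The space $X$ is connected and homogeneous, so it is enough to examine it near $x$. Take $P$ and $t$ from Proposition~\ref{p=local}. By Theorem~B(1) and Proposition~\ref{p=slice}(1), the fibers of $t$ are rational homology manifolds of dimension $n-s-u$. Hence $n\geq s+u$. Also $n\leq\dim X\leq d$, since $X$ embeds locally in $M$.

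The conditions in (1) are clearly necessary. Assume that they hold. By Theorem~B(2), $X$ is a generalized $n$-manifold. Write
\[P\cong W\times\RR,\qquad W=\RR^{s-1}\times\{t^s=0\}.\]
Then $W$ is a generalized $(n-1)$-manifold, and the first coordinate of $t^u$ defines a map $W\to\RR$ with local lifts. If $n\leq3$, then $W$ is a manifold by (T1). If $n=4$, it is a manifold by Proposition~\ref{p=slice}(3). If $n\geq5$, then $P$ has the disjoint disks property by Proposition~\ref{p=slice}(4), and is a manifold by (T3). This proves (1).

Suppose that $n\leq s+u+2$. By (T1) the fibers of $t$ are topological manifolds. Items (1) and (2) of Proposition~\ref{p=slice} show that $X$ is a generalized $n$-manifold of index $1$. It is therefore a manifold.

Suppose now that $n\geq d-2$. Let $P'$ be a small relatively compact open neighborhood of $x$ in $X$. We view it as a locally closed subset of a chart $\RR^d$ of $M$. If $\dim X=d$, then $P'$ has interior in $\RR^d$ \cite{HW}, so $X$ is a $d$-manifold. If $\dim X=d-1$, then $H^{d-1}_c(P'\cap O;\ZZ)\neq0$ for some open ball $O$ in which $P'\cap O$ is closed. By Alexander duality this group is $\widetilde H_0(O\setminus P';\ZZ)$, which is free, and so $n=d-1$. Otherwise $\dim X=d-2=n$. In every case $\dim X=n$, and $X$ is a generalized manifold. This proves (3), and (2) for $n=d$.

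Finally, let $n=d-1$. For a small ball $O$ around $x$, the component of $x$ in $P'\cap O$ is closed in $O\cong\RR^d$. Thus $i(X)=1$ by (T5), and (1) applies. \qed

\section{Proof of Theorem B}

We first construct a space $Z$ over $X$ on which $G$ acts and all equivariant sheaves are constant. This forces $Z$ to be a homology manifold over every field. We then compare $Z$ with $X$.

\subsection{The space $Z$.}
Products and inverses of families are families, and concatenations of paths are paths. Hence
\[\delta(g,h)=\inf\big\{\diam\big(\gamma([0,1])x\big):\ \gamma\text{ a path from }g\text{ to }h\big\}\]
is a pseudometric on $G$. Let $Z$ be the associated metric space, let $z=[1]$, and define $p\colon Z\to X$ by $p[g]=gx$. The map $p$ sends each open $\delta$-ball onto the $\rho$-ball of the same radius, so it is continuous and open.

The flows act continuously on $Z$ by left multiplication. Indeed, let $\delta(g_j,g)\to0$ and $t_j\to t$. Choose paths $\gamma_j$ from $g$ to $g_j$ whose tracks $\gamma_j([0,1])x$ shrink to $gx$. Follow $\phi_t\gamma_j$, and then let the time vary from $t$ to $t_j$. The resulting paths join $\phi_tg$ to $\phi_{t_j}g_j$, and their tracks shrink to $\phi_tgx$. The flows therefore act continuously on $X$ as well. Both actions of $G$ are transitive, and both spaces are countable unions of continuous images of cubes.

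Restricting a path to its initial segments gives:
\begin{itemize}
\item[$(*)$] if $\delta(g,h)<\varepsilon$, there is a path $\gamma$ from $1$ to $hg^{-1}$ such that $\gamma(\tau)[g]$ stays in the ball $B([g],\varepsilon)$.
\end{itemize}
In particular, the open balls of $Z$ and of $X$ are path connected.

The fibers of $p$ are totally disconnected. To see this, join two points of a connected subset of $p^{-1}(y)$ by an $\varepsilon$-chain in that subset. Each link is realized by a path whose track contains $y$ and has diameter less than $\varepsilon$. The concatenation has a track of diameter at most $2\varepsilon$. As $\varepsilon$ is arbitrary, the two points coincide.

A map of compacta with totally disconnected fibers does not lower dimension \cite{HW}. Together with the countable sum theorem, this gives
\begin{equation}\label{e=dim}
\dim Z\leq\dim X<\infty.
\end{equation}

\subsection{Local compactness.}

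\begin{lemma}\label{l=compact}
The spaces $Z$ and $X$ are locally compact.
\end{lemma}

\begin{proof}
Let $q$ be the largest integer such that $H^q(K,L;\ZZ)\neq0$ for some compact pair $L\subset K$ in $Z$, and fix a nonzero class $\alpha$ in this group. By continuity of cohomology and Zorn's lemma, we may assume that $\alpha$ restricts to zero on $(K_0,L)$ for every compact $K_0$ with $L\subset K_0\subsetneq K$. Fix $y\in K\setminus L$.

Let $\gamma$ be a path with $\gamma(0)=1$ and $\gamma(\tau)y\notin L$ for all $\tau$. We claim that $\gamma(1)y\in K$. Set
\[e_\tau=\gamma(\tau)^{-1},\qquad K'=\bigcup_\tau e_\tau K,\qquad L'=\bigcup_\tau e_\tau L.\]
Then $y\notin L'$. If the claim fails, $y$ has an open neighborhood $V$ in $K'$ that misses $L'\cup e_1K$.

The class $\alpha$ vanishes on $(K\setminus V,L)$, so it comes from $H^q_c(K\cap V)$. The restriction $H^q_c(V)\to H^q_c(K\cap V)$ is onto, because $H_c^{q+1}(V\setminus K)=0$ by the choice of $q$. We obtain a class $\alpha'\in H^q(K',L')$, coming from $H^q_c(V)$, with $e_0^*\alpha'=\alpha$ and $e_1^*\alpha'=0$. But $e_0$ and $e_1$ are homotopic as maps $(K,L)\to(K',L')$. This contradiction proves the claim.

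By $(*)$, the set $K$ contains every ball centered at $y$ that misses $L$. So $Z$ is locally compact at $y$, and hence everywhere. The same holds for its open image $X$.
\end{proof}

\begin{lemma}\label{l=motion}
There is a family $\omega\colon\RR^l\to G$ with $\omega(0)=1$ such that $\omega(Q)x$ is a neighborhood of $x$ in $X$ for every neighborhood $Q$ of $0$.
\end{lemma}

\begin{proof}
By Baire's theorem there are a family $g\colon\RR^k\to G$ and a closed cube $Q_0$ such that $g(Q_0)x$ has interior. Repeated subdivision gives cubes $Q_j$ with the same property that shrink to a point $a_0$. Put $\omega(a,b)=g(a_0+b)^{-1}g(a_0+a)$. For each $j$, choose $b\in Q_j-a_0$ such that $g(a_0+b)x$ is interior to $g(Q_j)x$. Then $\omega(Q_j-a_0,b)x$ is a neighborhood of $x$.
\end{proof}

\subsection{Equivariant sheaves.}
A \emph{$G$-sheaf} is a sheaf $\cF$ on $Z$ with an action of $G$ that covers the action on $Z$ and satisfies the following condition. If $\sigma$ is a section near $y$ and $\gamma$ is a path with $\gamma(\tau_0)=1$, then
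\[\gamma(\tau)\,\sigma(y)=\sigma(\gamma(\tau)y)\quad\text{for all $\tau$ near }\tau_0.\]

Every covering space of $Z$ is a $G$-sheaf of sets, because the flows lift to it. The sheaves $\cH_q(R)$ are also $G$-sheaves. Indeed, let $\sigma\in H_q^\BM(V;R)$. Choose a neighborhood $V'$ of $y$ and a compact interval $J$ around $\tau_0$ such that $\gamma(\tau)^{-1}V'\subset V$ for $\tau\in J$. These maps form an open embedding $J\times V'\to J\times V$. Pulling $\sigma$ back along it shows that the restriction of $\gamma(\tau)\sigma$ to $V'$ does not depend on $\tau\in J$.

\begin{lemma}\label{l=constant}
Every $G$-sheaf on $Z$ is constant.
\end{lemma}

\begin{proof}
Let $\xi\in\cF_z$ and $g\in G$. Extend the germ $g\xi$ to a section $\sigma$ over a ball $B$ centered at $[g]$. Given $h\in G$ with $[h]\in B$, take a path $\gamma$ as in $(*)$. The map
\[\tau\mapsto\gamma(\tau)^{-1}\sigma(\gamma(\tau)[g])\in\cF_{[g]}\]
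is locally constant. Comparing $\tau=0$ with $\tau=1$ gives $\sigma([h])=h\xi$. Thus $[h]\mapsto h\xi$ is a well defined continuous section over $Z$. Every germ of $\cF$ lies on exactly one of these sections.
\end{proof}

\begin{lemma}\label{l=corner}
Let $k$ be a field and $n_k=\dim_kZ$. Let $\cE$ be a bounded above complex of sheaves of $k$-vector spaces on $Z$ whose cohomology sheaves are constant, with stalk $E_q$ in degree $-q$. Suppose that for every nonempty connected open set $V$, the group $H^j_c(V;\cE)$ is zero for $j>0$ and nonzero for $j=0$. Then $E_q=0$ for $q<n_k$, and there are isomorphisms, natural in $\cE$,
\[H^{n_k}_c(V;k)\otimes E_{n_k}\cong H^0_c(V;\cE).\]
\end{lemma}

\begin{proof}
The spectral sequence $H^i_c(V;k)\otimes E_q\Rightarrow H_c^{i-q}(V;\cE)$ is concentrated in the columns $0\leq i\leq n_k$, so it converges. Some $E_q$ is nonzero; let $q_0$ be the least such index. Nothing occurs in total degree above $n_k-q_0$. The only term in that degree is the corner $(i,q)=(n_k,q_0)$, and it survives. It is nonzero for some connected $V$, so $n_k-q_0=0$. The isomorphism is the edge map.
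\end{proof}

Let $V\subset Z$ be open and connected. Every compact subset of $V$ lies in a continuum in $V$. Hence $H_j(V;R)=0$ for $j<0$, and the augmentation $H_0(V;R)\to R$ is onto, and is bijective when $R$ is a field. So Lemma~\ref{l=corner} applies to $\DD_k$, and gives:
\begin{equation}\label{e=field}
Z\text{ is an orientable $k$-homology $n_k$-manifold, and }H_c^{n_k}(V;k)\cong k.
\end{equation}
Set $n=n_\QQ$, and let $A_q$ be the stalk of the constant sheaf $\cH_q(\ZZ)$. Applied to $\DD_\ZZ\otimes\QQ$, the same lemma gives
\begin{equation}\label{e=integral}
A_q\otimes\QQ=0\ \text{ for }q<n,\qquad A_n\neq0.
\end{equation}

\subsection{The deck group and proof of item (1).}
The stabilizer of $x$ in $G$ acts on $Z$ by right multiplication. This defines a group $N$ of isometries whose orbits are the fibers of $p$. It commutes with the transitive group $G$, so it acts freely.

Identify $N$ with the closed set $p^{-1}(x)$ by $\nu\mapsto\nu z$. If $\nu_jz\to\nu z$, then $\nu_jgz=g\nu_jz\to\nu gz$ for every $g$, and so $\nu_j\to\nu$ uniformly on compact sets. Thus $N$ is a totally disconnected, locally compact group acting continuously. By van Dantzig's theorem it has a compact open subgroup $N_1$.

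The group $H^n_c(Z;\QQ)\cong\QQ$ is the direct limit of the groups $H^n_c(Z/N';\QQ)$ over the open subgroups $N'\subset N_1$. After shrinking $N_1$, we may therefore assume that it preserves the rational orientation of $Z$.

Choose a ball $B$ centered at $z$ so small that every $\nu$ with $\nu B\cap B\neq\emptyset$ lies in $N_1$. These elements generate a compact open subgroup $N_0$. The open set $V=N_0B$ is connected, and it is disjoint from $\nu V$ for $\nu\notin N_0$. So the restriction of $p$ to $V$ is the quotient map
\[\pi\colon V\to U=V/N_0,\]
where $U$ is an open neighborhood of $x$ in $X$.

We now use the usual transfer argument (compare \cite{Ra2}). Averaging over $N_0$ makes the constant sheaf $\QQ$ on $U$ a direct summand of $\pi_*\QQ$. For open $U'\subset U$ it gives
\begin{equation}\label{e=transfer}
H^*_c(U';\QQ)=H^*_c(\pi^{-1}U';\QQ)^{N_0}.
\end{equation}
The map $\pi$ is proper with totally disconnected fibers. By duality and \eqref{e=field}, the dualizing complex of $U$ over $\QQ$ is a summand of $(\pi_*\QQ)[n]$. Hence the rational homology sheaves of $U$ vanish outside degree $n$.

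If $U'$ is connected, $N_0$ permutes the components of $\pi^{-1}U'$ transitively and preserves the orientation. Then \eqref{e=transfer} gives $H^n_c(U';\QQ)\cong\QQ$, compatibly with inclusions. So the stalks in degree $n$ are $\QQ$. This proves (1), with $n(x)=n$.

\subsection{Integral homology.}

\begin{lemma}\label{l=discrete}
If $\dim X=n$, then $p$ is a local homeomorphism and $X$ is a $\ZZ$-homology $n$-manifold.
\end{lemma}

\begin{proof}
By \eqref{e=dim}, $\dim Z=n$. Keep the notation $\pi\colon V\to U$. From \eqref{e=top} and \eqref{e=integral} we get
\[\Hom(H^n_c(V;\ZZ),\ZZ)=A_n\neq0.\]
Since $H^n_c(V;\ZZ)$ has rank one, $A_n\cong\ZZ$. A generator $\mu\colon H^n_c(V;\ZZ)\to\ZZ$ is onto and $N_0$-invariant, and $\mu\circ\pi^*\neq0$ by \eqref{e=transfer}.

Let $N'\subset N_0$ be an open normal subgroup of index $j$. Then $V/N'\to U$ is a regular covering of degree $j$. So $U$ is covered by open sets $U'$ such that $\pi^{-1}U'$ is a disjoint union of $j$ open sets, permuted transitively by $N_0$. For $\alpha\in H_c^n(U';\ZZ)$, the class $\pi^*\alpha$ is a sum of $j$ translates of one class, and hence $\mu(\pi^*\alpha)\in j\ZZ$. Such classes $\alpha$ generate $H^n_c(U;\ZZ)$.

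Thus $j$ divides the nonzero homomorphism $\mu\circ\pi^*$, and the possible indices $j$ are bounded. The profinite group $N_0$ is therefore finite. As it acts freely, $p$ is a local homeomorphism.

It remains to show that $A_q=0$ for $q\neq n$. For $q>n$ this follows from $\dim Z=n$. Let $\ell$ be a prime. Since $\mu$ is onto, the group $H^n_c(V;\FF_\ell)=H^n_c(V;\ZZ)\otimes\FF_\ell$ is nonzero, so $n_{\FF_\ell}=n$. Consider the exact sequences
\[0\to A_q/\ell A_q\to\cH_q(\FF_\ell)_z\to\{a\in A_{q-1}:\ell a=0\}\to0.\]
By \eqref{e=field}, the middle term is zero for $q\neq n$. For $q=n$, the first two terms both have order $\ell$. Hence every $A_q$ is torsion free, and \eqref{e=integral} gives $A_q=0$ for $q<n$.
\end{proof}

\subsection{Small loops and proof of item (2).}
A generalized $n$-manifold has dimension $n$. Conversely, assume that $\dim X=n$. By Lemma~\ref{l=discrete} and (T2), we only need to prove that $X$ is locally simply connected. We do this by applying the preceding lemmas to a second system of flows.

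\begin{lemma}\label{l=cover}
Every connected open neighborhood $U$ of a point of $X$ contains a neighborhood $U_0$ of that point over which all covering spaces of $U$ are trivial.
\end{lemma}

\begin{proof}
We may assume that the point is $x$. Take $\omega$ from Lemma~\ref{l=motion}, and define a homeomorphism of $X\times\RR^l$ by $\Psi(y,a)=(\omega(a)y,a)$. Choose compactly supported functions $\chi_1$ on $X$ and $\chi_2$ on $\RR^l$, the first continuous and the second smooth, equal to $1$ near $x$ and near $0$. Take their supports so small that $\Psi$ maps their product into $U\times\RR^l$.

Consider the following $2l$ continuous flows on $X\times\RR^l$:
\begin{itemize}
\item[--] the translations in the coordinates $a_j$;
\item[--] the flows $\Psi\psi^j_t\Psi^{-1}$, where $\psi^j$ is the flow of $\chi_1(y)\chi_2(a)\,\partial/\partial a_j$.
\end{itemize}
They all preserve $U\times\RR^l$. Let $X_1$ be the orbit of $(x,0)$.

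For small $a$ and $a'$, flows of the second kind take $(x,0)$ to $(\omega(a)x,a)$, and translations then take it to $(\omega(a)x,a')$. The whole trajectory has small diameter. By Lemma~\ref{l=motion}, every ball of $X_1$ centered at $(x,0)$ thus contains a neighborhood of $(x,0)$ in $X\times\RR^l$. By homogeneity, $X_1$ is an open subset of $U\times\RR^l$ and its orbit topology is the induced one.

The covering and rational dimensions of $X_1$ are both $n+l$. By Lemma~\ref{l=discrete}, the associated map $Z_1\to X_1$ is a local homeomorphism. So there is a neighborhood $U_0$ of $x$ whose inclusion in $U$ factors as
\[U_0\to Z_1\to X_1\to U.\]
By Lemma~\ref{l=constant}, any covering of $U$ pulls back to a trivial covering of $Z_1$. It is therefore trivial over $U_0$.
\end{proof}

Let $\cU$ be an open cover of $U$. The normal subgroup of $\pi_1(U)$ generated by the loops lying in members of $\cU$ is the group of a covering space \cite[\S2.5]{Sp}. By Lemma~\ref{l=cover}, it contains every loop in $U_0$. Hence such a loop extends to a map into $U$ of a disk with finitely many holes, and the boundaries of the holes can be sent to loops as small as we wish.

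Take $U$ relatively compact. Fix numbers $\varepsilon_j>0$ whose sum $\varepsilon$ is so small that the closed $\varepsilon$-neighborhood $K$ of $U$ is compact. By compactness there are $\eta_j>0$ such that every loop in $K$ of diameter less than $\eta_j$ has extensions of the above kind with diameter less than $\varepsilon_j$.

Start with a loop in $U_0$, and extend it so that the loops around the holes have diameter less than $\eta_1$. At step $j$, extend into each hole by a map of diameter less than $\varepsilon_j$, leaving new holes whose loops have diameter less than $\eta_{j+1}$. Take the new holes in the interior of the old ones, and of diameter less than $1/j$ in the disk. Everything that is added inside one hole from step $j$ on has diameter at most $2\sum_{i\geq j}\varepsilon_i$. The process therefore converges to a continuous map of the whole disk into $K$. Since $K$ can be taken arbitrarily small, $X$ is locally simply connected. This proves (2).

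\subsection{Proof of item (3).}
Assume that $X$ is a topological manifold. By Lemma~\ref{l=discrete}, so is $Z$. We show that its local fundamental class is represented by a chain of families.

Let $S_q$ be the rational vector space with basis the families $\sigma\colon\Delta^q\to G$. For $A\subset Z$, let $S(A)$ be the chain complex spanned by those $\sigma$ with $\sigma(\Delta^q)z\subset A$. Faces, subdivisions and prisms of families are families. Just as for singular chains, passing to the direct limit under barycentric subdivision preserves homology and turns $V\mapsto S(V)$ into a complex of flabby cosheaves. This is the complex of compactly supported sections of a complex $\cS$ of $c$-soft sheaves \cite[\S V.1]{Br}. Thus
\[H_c^{-q}(V;\cS)=H_q(S(V)),\]
and the cohomology sheaves of $\cS$ have stalks $H_q(S(Z),S(Z\setminus y))$.

These are $G$-sheaves under left multiplication. Indeed, let $\xi$ be a chain whose boundary is supported away from $y$, and let $\gamma$ be a path with $\gamma(\tau_0)=1$. For $\tau$ near $\tau_0$, the prism along $\gamma$ is a homology from $\xi$ to $\gamma(\tau)\xi$, modulo chains that miss a fixed neighborhood of $y$.

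Lemmas~\ref{l=constant} and~\ref{l=corner} apply both to $\cS$ and to the analogous complex built from rational singular chains. The chain map $\sigma\mapsto\sigma z$ is onto in homology of degree zero. By naturality, the map
\[H_n(S(Z),S(Z\setminus z))\to H_n(Z,Z\setminus z;\QQ)\]
is onto. After subdividing, we get $\xi\in S_n$ such that the singular chain $\xi x$ lies in a chart of $X$ and generates $H_n(X,X\setminus x;\QQ)$.

Normalize the chart to send $x$ to $0$. Extend it from the support of $\xi x$ to a continuous map $h$ from the ambient space to $\RR^n$. For $y$ close to $x$, the straight homotopy from $h(\xi x)$ to $h(\xi y)$ keeps the boundary away from $0$. So $h(\xi y)$ is nonzero in $H_n(\RR^n,\RR^n\setminus0;\QQ)$.

Let $K$ and $L$ be the supports of $\xi y$ and $(\partial\xi)y$; they are compact subsets of $Gy$. The pullback by $h$ of a generator of $H^n(\RR^n,\RR^n\setminus0;\QQ)$ is nonzero in $H^n(K,L;\QQ)$, since it pairs nontrivially with $\xi y$. Hence $n(y)=\dim_\QQ Gy\geq n$. This completes the proof of Theorem~B. \qed

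\section{Proof of Proposition~\ref{p=local}}

Choose smooth coordinates $(t^s,t^u,t^c)$ centered at $x$ whose three axes are tangent to $E^s_x$, $E^u_x$ and $E^c_x$. Near $x$, the local stable leaves are graphs of $\frac12$-Lipschitz functions of $t^s$, and they vary continuously. Let $\sigma^s(y,a)$ be the point of the local stable leaf of $y$ at which $t^s=a$. Define $\sigma^u(y,a)$ in the same way, using unstable leaves and $t^u$.

The point $\sigma^s(y,a)$ is obtained from $y$ by applying the flows of one foliation chart, for times that depend continuously on $(y,a)$. So $\sigma^s$ is continuous for the topology of $X$, and likewise $\sigma^u$. There is a constant $C$ such that
\begin{equation}\label{e=slide}
\rho(y,\sigma^s(y,a))\leq C|a-t^s(y)|,\qquad\rho(y,\sigma^u(y,a))\leq C|a-t^u(y)|.
\end{equation}

Put $t=(t^s,t^u)$. For $y\in X$ near $x$ and $b=(b^s,b^u)$ near $0$, define
\[y_0=y,\qquad y_{2j+1}=\sigma^s(y_{2j},b^s),\qquad y_{2j+2}=\sigma^u(y_{2j+1},b^u).\]
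Each step corrects one of the two coordinates and changes the other by at most half the correction. Hence $|t(y_j)-b|\leq2^{2-j}|t(y)-b|$. By \eqref{e=slide}, the distances $\rho(y_j,y_{j+1})$ are bounded by a geometric series with sum $8C|t(y)-b|$.

By Theorem~B(1), $x$ has a compact neighborhood in $X$. For $(y,b)$ close enough to $(x,0)$, the sequence is defined for all $j$, stays in this neighborhood, and converges uniformly. Its limit $\lambda(y,b)\in X$ is continuous and satisfies $t(\lambda(y,b))=b$ and $\lambda(y,t(y))=y$. So $t$ has local lifts near $x$.

Finally, consider $(a,y)\mapsto\sigma^s(y,a)$ on the product of a small ball in $\RR^s$ with a small neighborhood of $x$ in $X\cap\{t^s=0\}$. It is a homeomorphism onto an open neighborhood $P$ of $x$, with inverse $y\mapsto(t^s(y),\sigma^s(y,0))$. \qed

\section{Proof of Proposition~\ref{p=slice}}

We write $W_b=t^{-1}(b)$.

\subsection{The fibers and their index.}
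Fix $y\in W_b$. Consider the germs of maps between $(W,y)$ and $(W_b\times\RR^m,(y,b))$ given by
\[\alpha(w)=(\lambda(w,b),t(w)),\qquad\beta(v,b')=\lambda(v,b').\]
The compositions $\beta\alpha$ and $\alpha\beta$ are homotopic to the identity through
\[w\mapsto\lambda\big(\lambda(w,(1-\tau)t(w)+\tau b),t(w)\big)\]
and
\[(v,b')\mapsto\big(\lambda(\lambda(v,(1-\tau)b+\tau b'),b),b'\big).\]
All these maps preserve the $\RR^m$-coordinate and restrict to the identity on the fiber over $b$. So they send no other point to the base point, and excision gives
\[H_q(W,W\setminus y;R)\cong H_{q-m}(W_b,W_b\setminus y;R).\]
The same homotopies show that $W$ is locally contractible at $y$ if and only if $W_b$ is. In finite dimension, local contractibility is equivalent to the ANR property \cite{Bo}. This proves (1).

If $W$ is an ANR, the fibers are even locally uniformly contractible. Indeed, a local contraction $h_\tau$ of $W$ gives the fiberwise contraction $w\mapsto\lambda(h_\tau(w),t(w))$.

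For (2), fixing one coordinate at a time reduces us to $m=1$. Given a nondecreasing, piecewise linear surjection $\kappa\colon\RR\to\RR$ with finitely many pieces, put
\[W^\kappa=\{(w,\tau)\in W\times\RR:\ t(w)=\kappa(\tau)\}.\]
This is $W$ with a collar $W_b\times J$ inserted for each nondegenerate interval $J=\kappa^{-1}(b)$. The function $\tau$ on $W^\kappa$ has the local lifts
\[((w,\tau),\tau')\mapsto(\lambda(w,\kappa(\tau')),\tau').\]
Its fibers are fibers of $t$, so $W^\kappa$ is a generalized manifold by (1).

Insert a single collar, at the level $b$. The component of $W^\kappa$ containing $\{y\}\times J$ contains a copy of a nonempty open subset of $W$, because $t$ is open. It also contains the open set $Y\times\Int J$, where $Y$ is the component of $y$ in $W_b$. By (T3), $i(Y)=i(W)$.

\subsection{Dimension three.}
In the situation of (3), the fibers are surfaces, by (1) and (T1). In view of (T6), it is enough to give each point $y_0$ an open neighborhood whose fibers are open disks.

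Choose a compact neighborhood $K$ of $y_0$ and an open neighborhood $B\subset\Int K$ with the following properties, for every $b$:
\begin{itemize}
\item[--] $W_b\cap K$ is contractible in $W_b$, and so contains no closed surface;
\item[--] $W_b\cap B$ is contractible in $W_b\cap\Int K$.
\end{itemize}
Let $I$ be an open interval around $t(y_0)$ on which $\lambda(y_0,b)\in B$. For $b\in I$, let $O_b$ be the component of $\lambda(y_0,b)$ in $W_b\cap B$. The union $O$ of the $O_b$ is open: a curve in $O_b$ can be pushed by $\lambda$ to the nearby fibers, and the fibers are locally uniformly path connected.

A simple closed curve in $O_b$ is null-homotopic in the surface $W_b\cap\Int K$, so it bounds a disk there. This disk is unique, as there is no closed surface in $W_b\cap K$. Exhaust $O_b$ by compact connected subsurfaces $\Sigma_j$ with $\Sigma_j\subset\Int\Sigma_{j+1}$. Each $\Sigma_j$ lies in the disk $\Delta_j$ bounded by one of its boundary curves, since otherwise capping off all these curves would give a closed surface. By uniqueness, $\Delta_j\subset\Int\Delta_{j+1}$. Hence $V_b=\bigcup_j\Delta_j$ is an open disk in $W_b\cap\Int K$ containing $O_b$.

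We claim that a point $w\in W_b\cap K$ lies outside $V_b$ if and only if some continuum in $(W_b\cap K)\setminus O$ joins $w$ to the frontier of $K$.

If $w\in V_b$, such a continuum would have to cross some $\partial\Delta_j\subset O$, so none exists. Suppose that $w\notin V_b$. The component $\Sigma$ of $w$ in $W_b$ is not contained in $K$, and $\Sigma\setminus\Delta_j$ is path connected. So $w$ is joined to the frontier of $K$ by a curve in $(W_b\cap K)\setminus\Delta_j$. A Hausdorff limit of these curves is the required continuum.

The condition in the claim is preserved under Hausdorff limits, so it defines a closed subset of $K\cap t^{-1}(I)$. Therefore $V=\bigcup_{b\in I}V_b$ is open in $W$. Applying (T6) to $t\colon V\to I$ proves (3).

\subsection{Disjoint disks.}
In the situation of (4), put $E=W\times\RR$ and $\theta(w,a)=t(w)$. The map $\theta$ has local lifts, again denoted by $\lambda$. By (1) and (T4), each fiber $E_b=W_b\times\RR$ has the disjoint arcs property, and each $E_b\times\RR$ has the disjoint disks property.

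Let $D=D_1\sqcup D_2$ be a union of two disks, let $\varphi\colon D\to E$ be continuous, and let $\varepsilon>0$. We say that a map \emph{separates} $A\subset D$ if the images of $A\cap D_1$ and $A\cap D_2$ are disjoint. We must approximate $\varphi$ by a map that separates $D$.

Approximate $\theta\varphi$ by a function $h$ that is linear on the simplices of a triangulation and injective on its vertices. Replacing $\varphi$ by $\lambda(\varphi,h)$, we may assume that $\theta\varphi=h$. Call a map $\varphi'\colon D\to E$ \emph{level} if $\theta\varphi'=h$. There is $\eta>0$ such that any two level maps $\eta$-close to $\varphi$ are homotopic through level maps $\varepsilon$-close to $\varphi$: take a small homotopy in the ANR $E$ and apply $\lambda(\cdot,h)$.

Each set $h^{-1}(b)$ is a polyhedron of dimension at most one. So the restriction of $\varphi$ to it can be approximated by a separating map into $E_b$. Extend this to a map of $D$ close to $\varphi$, and apply $\lambda(\cdot,h)$. We obtain a level map, $\eta$-close to $\varphi$, that separates $h^{-1}(b)$. It then separates $h^{-1}(I_b)$ for some open interval $I_b$ around $b$.

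By compactness there are levels $b_0<\dots<b_k$, none of them the value of $h$ at a vertex, with $h(D)\subset(b_0,b_k)$, and level maps $\varphi_1,\dots,\varphi_k$ that are $\eta$-close to $\varphi$, such that $\varphi_j$ separates $h^{-1}[b_{j-1},b_j]$.

Choose $\kappa$ so as to insert collars at $b_1,\dots,b_{k-1}$. Form $E^\kappa$ using $\theta$, and $D^\kappa$ using $h$. Define
\[\Phi\colon D^\kappa\to E^\kappa,\qquad\Phi(a,\tau)=(\varphi^\tau(a),\tau).\]
Here $\varphi^\tau=\varphi_j$ when $\kappa(\tau)\in(b_{j-1},b_j)$, and along $\kappa^{-1}(b_j)$ the map $\varphi^\tau$ runs through a homotopy as above from $\varphi_j$ to $\varphi_{j+1}$.

The images of $D_1^\kappa$ and $D_2^\kappa$ meet only inside the open collars, and these have the disjoint disks property. Choose a compact subpolyhedron of $D^\kappa$ that maps into the open collars and contains all coincidence points in its interior. Perturb $\Phi$ so that it separates this subpolyhedron, and extend the perturbation using the ANR property of $E^\kappa$. If the perturbation is small, no coincidences appear elsewhere. We get a map $\Phi'$, as close to $\Phi$ as we wish, with $\Phi'(D_1^\kappa)\cap\Phi'(D_2^\kappa)=\emptyset$.

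It remains to remove the collars. Near the levels $b_j$ the function $h$ is a product projection. So there is a homeomorphism $\iota\colon D\to D^\kappa$ whose composition with the projection $D^\kappa\to D$ is arbitrarily close to the identity. Let $\kappa'$ be a strictly increasing continuous function close to $\kappa$, and define
\[\Lambda(e,\tau)=\lambda(e,\kappa'(\tau))\]
on the compact set $\Phi'(D^\kappa)$. If $\Lambda(e,\tau)=\Lambda(e',\tau')$, then applying $\theta$ gives $\tau=\tau'$, and the distance from $e$ to $e'$ tends to zero uniformly as $\kappa'\to\kappa$. So for $\kappa'$ close to $\kappa$, the map $\Lambda$ keeps the two compact sets $\Phi'(D_i^\kappa)$ disjoint. Then $\Lambda\Phi'\iota$ separates $D$ and is $2\varepsilon$-close to $\varphi$. This proves (4) and completes the proof of Proposition~\ref{p=slice}. \qed

\end{document}
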